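# The Jouanolou foliations: quasiconformal stability, Cantor Julia sets and moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$, we prove that the whole topological conjugacy class of the Jouanolou foliation $\mathcal J_d$ is open, and that nearby members are conjugate by transversely quasiconformal homeomorphisms. Every foliation in this class has a Julia set that is transversely a Cantor set of Hausdorff dimension less than two, and every leaf accumulates on the whole Julia set. This proves a conjecture of Alvarez and Deroin. We also identify the Fatou quotient of $\mathcal J_d$ and prove an infinitesimal Torelli theorem.

## 1. Introduction

Fix $d\ge2$ and put $N=d^2+d+1$. The Jouanolou foliation $\mathcal J_d$ of $\mathbb P^2$ is induced by $z_2^d\partial_1+z_3^d\partial_2+z_1^d\partial_3$. It has $N$ singular points. A *leaf* always means a leaf of the regular part.

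### Previous results

Alvarez and Deroin [AD] proved that $\mathcal J_2$ is structurally stable and that its Fatou set is a disc bundle over the Klein quartic. They conjectured that its Julia set has measure zero and is transversely a Cantor set. Deroin stated this conjecture for all degrees [D, Conjecture 4.2]. They also conjectured that the Fatou quotient defines a covering from the stability component of $\mathcal J_2$, modulo projective equivalence, to the moduli space of curves of genus three.

Gehlawat [G] proved that $\mathcal J_d$ is structurally stable for all $d\ge 2$. He showed that its Fatou set is a disc bundle over a curve of genus $d(d+1)/2$, and that its Julia set has no transversely isolated points. He left open total disconnectedness, zero measure, and the conformal type of the curve [G, Problems 10.1 and 10.2].

Corrêa and Reis [CR] then proved that every leaf of $\mathcal J_d$ accumulates on at least $\max\{1,3\lfloor (d+1)/2\rfloor-3\}$ singular points. This excludes exceptional minimal sets, as Camacho and de Figueiredo [CF] had done for $d\le5$.

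### New results

Let $\mathcal C_d\subset\operatorname{Fol}(\mathbb P^2,d)$ be the set of all foliations topologically conjugate to $\mathcal J_d$. The main theorem of [G] says that $\mathcal J_d$ is an interior point of $\mathcal C_d$.

**Theorem A.** *The set $\mathcal C_d$ is open, so each of its members is structurally stable. Every $\mathcal F'$ close to $\mathcal F\in\mathcal C_d$ is conjugate to $\mathcal F$ by a transversely quasiconformal homeomorphism isotopic to the identity. The dilatation tends to $1$ as $\mathcal F'\to\mathcal F$.*

For $\mathcal F\in\mathcal C_d$, let $D(\mathcal F)$ and $J(\mathcal F)$ be the images under a conjugacy of the Fatou set of $\mathcal J_d$ and of its complement, the Julia set. Let $B(\mathcal F)$ be the space of leaves in $D(\mathcal F)$. It is a compact Riemann surface.

**Theorem B.** *Let $\mathcal F\in\mathcal C_d$.*

1. *$J(\mathcal F)$ is transversely a Cantor set of Hausdorff dimension less than $2$. In particular it has zero Lebesgue measure, both transversely and in $\mathbb P^2$.*
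2. *The closure of every leaf $\ell$ is $\ell\cup J(\mathcal F)$. In particular every leaf accumulates on all $N$ singular points.*

By (2), our definitions do not depend on the conjugacy. They also agree with the usual ones on the neighbourhood of $\mathcal J_d$ studied in [G]. There the Fatou set is the saturation of a compact transverse surface meeting each leaf at most once. By Theorem B, such a surface misses $J(\mathcal F)$, and so it projects onto the connected curve $B(\mathcal F)$.

**Theorem C.**

1. *$B(\mathcal J_d)$ is isomorphic to the plane curve $x^{d+1}y+y^{d+1}z+z^{d+1}x=0$.*
2. *The curves $B(\mathcal F)$ form a holomorphic family over $\mathcal C_d$. At every point, the kernel of its Kodaira–Spencer map is the tangent space to the $\mathrm{PGL}_3(\mathbb C)$-orbit, and its rank is $d^2+4d-6$. For $d=2,3$, a local slice transverse to the orbits therefore maps biholomorphically onto an open subset of Teichmüller space.*

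For $d\geq3$ the curve in (1) has exactly $3N$ automorphisms [H]. Thus Problems 10.1 and 10.2 of [G] are both solved. Part (2) gives the local part of the covering conjecture of [AD]. We do not prove its global part.

The main new tool is an Abel differential equation with real coefficients, which continues a holonomy map of $\mathcal J_d$ to an entire half-plane (§3). It exhibits the Julia set as the limit set of $d$ conformal contractions (§4). Stability is then proved by integrating a log-Lipschitz vector field (§6). From [G] we use the facts (G1)–(G3) below, but not its stability theorem.

## 2. Preliminaries

In the coordinates $(z_1,z_2,z_3)=(x,-y,(-1)^dz)$, the foliation $\mathcal J_d$ is defined by
$$V=y^d\partial_x-z^d\partial_y+x^d\partial_z .$$
The following facts are in [G, Theorem 6.1, Proposition 6.3 and §7], which builds on [AD].

**(G1)** There is a smooth homogeneous function $H$ on $\mathbb C^3\setminus\{0\}$ that is a symmetric function of $|x|^2,|y|^2,|z|^2$, with positive partial derivatives $b_1,b_2,b_3$ in these variables, and has the following properties. The zero set $B\subset\mathbb P^2$ of
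$$\beta=V(H)=b_1\bar xy^d-b_2\bar yz^d+b_3\bar zx^d$$
is a smooth compact connected surface of genus $d(d+1)/2$, transverse to $\mathcal J_d$. The Fatou set $D$ is the saturation of $B$. Each leaf in $D$ is a disc meeting $B$ once.

We give $B$ its transverse complex structure and write $\Pi:D\to B$ for the holomorphic projection. Put $J=\mathbb P^2\setminus D$.

**(G2)** The singular points are hyperbolic, meaning that the eigenvalue ratio is not real. They are sources of a smooth real vector field $W$ tangent to the leaves. This field points strictly inward on the boundaries of arbitrarily thin tubular neighbourhoods of $B$.

**(G3)** Along $W$-orbit segments contained in a fixed compact set disjoint from $B$ and from the singular points, the derivative of holonomy grows uniformly exponentially with time.

We first transfer this structure to a neighbourhood of an arbitrary point of $\mathcal C_d$. For a foliation $\mathcal F_a$, let $M_a$ be its regular part. For $m\in M_a$, let $T_m$ be the projective line through $m$ that is Fubini–Study orthogonal to the leaf. Give it a standard affine coordinate $t$ centred at $m$, unique up to rotation, and put $T_m(r)=\{|t|<r\}$. We use $c,C$ for positive constants.

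**Lemma 1.** *Let $\mathcal F_0\in\mathcal C_d$. There are a parameter ball $P=\{\mathcal F_a\}$ about $\mathcal F_0$, a smooth compact connected surface $B$, an open set $A$ and a compact set $X$, with $B\subset A\subset X\subset M_a$ for all $a$. There are also leaf paths $\gamma_m$ from each $m\in M_a$ to a point $\Phi(m)\in X$, continuous in $(m,a)$, with the following properties.*

*(a) The singularities of $\mathcal F_a$ are hyperbolic and $B$ is transverse to $\mathcal F_a$. For $a=0$, the saturation of $B$ is $D(\mathcal F_0)$.*

*(b) $\Phi(\overline A)\subset A$. The paths $\gamma_m$, $m\in\overline A$, lie in a tubular neighbourhood of $B$ whose fibres are discs in leaves of $\mathcal F_a$.*

*(c) If $m\in X$ and $\Phi(m)\notin A$, then holonomy backwards along $\gamma_m$ is a univalent map*
$$f_m:T_{\Phi(m)}(2r)\to T_m,\qquad f_m(0)=0,\qquad c\le|f_m'|\le\tfrac12,$$
*where $r,c>0$ do not depend on $(m,a)$.*

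*If $\mathcal F_0=\mathcal J_d$, we may take $B$ from (G1), and $X$ may contain any given compact subset of $M_0$.*

*Proof.* Let $h$ be a conjugacy from $\mathcal J_d$ to $\mathcal F_0$.

*Singularities.* The foliation $\mathcal F_0$ has $N$ distinct singular points, so all are nondegenerate. By Remmert–Stein, $h$ sends local separatrices to local separatrices. Their holonomies are topological contractions, so the multipliers do not have modulus one. A real eigenvalue ratio would force modulus one. Hence the singularities are hyperbolic.

Poincaré linearization with parameters gives, near each singular point, holomorphic coordinates $w=w(m,a)$ in which $\mathcal F_a$ is generated by
$$w_1\partial_{w_1}+\lambda(a)w_2\partial_{w_2},\qquad \lambda(a)\notin\mathbb R. \tag{1}$$
For complex times $t$ on the real line $\operatorname{Re}t=\operatorname{Re}(\lambda t)$, the flow multiplies $|w|$ by $e^{\operatorname{Re}t}$, and $|t|\le C|\operatorname{Re}t|$. We call the resulting leaf paths *radial*.

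*The surface.* The image under $h$ of the surface in (G1) is a continuous section of the holomorphic submersion $D(\mathcal F_0)\to B(\mathcal F_0)$. Approximate it by a smooth section $B$. Cut-off translations in small leafwise geodesic discs give a leaf-preserving homeomorphism that carries the first section to the second. We absorb this homeomorphism into $h$. For $a$ near $0$, leafwise geodesic discs of a fixed small radius centred on $B$ form a tubular neighbourhood of $B$.

*The case $a=0$.* Transport the flow of $W$ by $h$. Let $A$ be the image of a tube from (G2), so thin that $\overline A$ lies in the tubular neighbourhood just constructed. Let $X$ be the image of the complement of small source balls. Choose $\varepsilon$ so that the balls $|w|\le\varepsilon$ miss $X$. Let $X'$ be the complement of the balls $|w|<\varepsilon/2$.

For $m\in X'$, let $\gamma_m$ be the transported orbit of duration $t_0$. For large $t_0$, its endpoint lies in the interior of $X$, and (b) holds. If $m\in X$ and $\Phi(m)\notin A$, the whole path lies in $X\setminus A$.

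By (G3), the corresponding backward holonomies of $\mathcal J_d$ contract normal discs of a fixed radius once the duration reaches some fixed value. By composition, they are defined on discs of a fixed radius for every duration. The diameters of their images tend uniformly to zero as $t_0\to\infty$. Both properties pass to $\mathcal F_0$ by uniform continuity of $h^{\pm1}$. The holonomies of $\mathcal F_0$ are holomorphic, so Cauchy's estimate gives $|f_m'(0)|<1/4$ for large $t_0$. Fix such a $t_0$.

*Nearby parameters.* Lift each $\gamma_m$, $m\in X'$, to the $\mathcal F_a$-leaf through $m$, using the normal discs along $\gamma_m$. This compact family of paths and their holonomies vary continuously with $a$. Hence (b), (c) and $\Phi(X')\subset X$ hold for small $P$ and $r$. Finally, for $0<|w(m,a)|<\varepsilon$, define $\gamma_m$ instead to be the radial path to $|w|=\varepsilon$, followed by the path already constructed from there. ∎

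Let $D_a$ be the $\mathcal F_a$-saturation of $B$. The set $\{(m,a):m\in D_a\}$ is open.

**Lemma 2.** *Every leaf in $D_a$ is simply connected and meets $B$ exactly once. Moreover $D_a=\bigcup_n\Phi^{-n}(A)$.*

*Proof.* Let $\tilde\ell$ be the universal cover of a leaf meeting $B$. The paths $\gamma_m$ define a continuous lift $\tilde\Phi$ of $\Phi$. By (b), the preimage of $A$ is a disjoint union of relatively compact open sets $A_b$, indexed by the points $b$ above $B$, and $\tilde\Phi(\overline{A_b})\subset A_b$. The sets $E_b=\bigcup_n\tilde\Phi^{-n}(A_b)$ are therefore open and disjoint.

Fix $b$. Let $\mu(m)$ be the norm of the derivative of holonomy from $m\in\tilde\ell$ to $b$. This is a positive continuous function. Suppose $m$ lies in a fixed compact subset of $\tilde\ell$ and first enters $A_b$ at time $n$. Applying (c) to all steps but the first and last gives $\mu(m)\ge c2^n$. So $n$ is bounded on that compact set.

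A limit point of $E_b$ therefore has an iterate in $\overline{A_b}$, and belongs to $E_b$. Hence $E_b=\tilde\ell$, and there is only one point $b$. All the assertions follow. ∎

## 3. An Abel equation

In §§3–4 the foliation is $\mathcal J_d$. Put $\omega=e^{2\pi i/N}$. Both $\mathcal J_d$ and $B$ are invariant under complex conjugation and under
$$\tau[x:y:z]=[x:\omega^{d+1}y:\omega z],\qquad \sigma[x:y:z]=[(-1)^{d+1}y:-z:x].$$
The group $G=\langle\tau\rangle$ has order $N$. It fixes the coordinate points $e_1,e_2,e_3\in B$ and acts freely elsewhere. The map $\sigma$ has order three, normalizes $G$, and sends $e_1\mapsto e_3\mapsto e_2\mapsto e_1$. Put $\widehat G=\langle\sigma,\tau\rangle$.

The line $L=\{y=0\}$ contains no singular point. It is transverse to the foliation except at $e_1$, where $\Pi|_L$ has local degree $d+1$. The function
$$k=(z/x)^N$$
identifies $L/G$ with $\widehat{\mathbb C}$. Let $Z=k(J\cap L)$, a compact subset of $\mathbb C^*$.

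We use the $G$-invariant functions
$$p=\frac{z^{d+1}}{x^dy},\qquad q=\frac{y^dz}{x^{d+1}},\qquad\text{so that}\qquad qp^d=(z/x)^N,\quad q^{d+1}/p=(y/x)^N.$$
Monomial reductions of this kind have been used to study the non-integrability of $\mathcal J_d$; see [MMNS]. Along $V$,
$$\frac{\dot p}{p}=\frac{x^d}{z}(d+1+p-dq),\qquad \frac{\dot q}{q}=\frac{x^d}{z}\bigl(1-dp-(d+1)q\bigr). \tag{2}$$
We follow leaves along paths on which $p$ is real and positive. With $q'$ denoting the derivative in $p$, this gives
$$p\,q'=q\,R(p,q),\qquad R=\frac{1-dp-(d+1)q}{d+1+p-dq},\qquad 0<p<\infty. \tag{3}$$

Both ends of the interval can be made regular. With $K=qp^d$ and $s=1/p$, equation (3) becomes
$$\partial_sK=-\frac{NK(1-Ks^d)}{1+(d+1)s-dKs^{d+1}}.$$
With $Q=qp^{-1/(d+1)}$ and $s=p^{1/(d+1)}$, it becomes
$$\partial_sQ=-\frac{NQ(s^d+Q)}{d+1+s^{d+1}-dsQ}.$$
Both equations are regular at $s=0$.

Thus each $k\in\mathbb C$ determines a unique solution near $p=\infty$ with $K\to k$. If this solution exists for all $p>0$ and $Q$ has a finite limit as $p\to0$, call that limit $\kappa(k)$. By uniqueness and holomorphic dependence on initial conditions, $\kappa$ is holomorphic and injective on an open set, and commutes with conjugation. The zero solution gives $\kappa(0)=0$.

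Let $\mathbb H$ denote the upper half-plane.

**Lemma 3.** *The map $\kappa$ is defined on all of $\mathbb H$, and $\kappa(\mathbb H)\subset\mathbb H$. In particular $\kappa'(0)>0$.*

*Proof.* Let $k\in\mathbb H$. Direct calculation gives
$$p\,(\arg q)'=\operatorname{Im}R=-\frac{N(1+p)\operatorname{Im}q}{|d+1+p-dq|^2}. \tag{4}$$
So $\arg q$ increases as $p$ decreases. On the sector $\arg k\le\arg q\le\pi$ we have $|d+1+p-dq|\ge c(1+p+|q|)$, so $R$ is bounded there. The solution cannot reach the negative real axis, because solutions through real points are real. It therefore exists in $\mathbb H$ for all $p>0$.

The total variation of $\arg q$ is at most $\pi$. By (4), the function $\operatorname{Im}q/(1+|q|^2)$ is integrable in the variable $\log p\in(-\infty,0)$. It is Lipschitz in that variable, because $R$ is bounded. Hence it tends to zero as $p\to 0$. All limit points of $q$ in $\widehat{\mathbb C}$ therefore lie in $[-\infty,0]$.

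On that interval $R(0,q)\ge1/(d+1)$. So $\operatorname{Re}R\ge1/(d+2)$ for small $p$, and $q=O(p^{1/(d+2)})$. Then
$$p(\log Q)'=R-\frac1{d+1}=O(p+|q|)$$
is integrable in $\log p$, so $Q$ has a finite limit. This limit is not real, by uniqueness for the equation satisfied by $Q$. It therefore lies in $\mathbb H$. ∎

Call $k\in\widehat{\mathbb C}$ a *vertex* if the corresponding points of $L$ lie on a leaf through $e_1$, $e_2$ or $e_3$. Both $0$ and $\infty$ are vertices.

**Lemma 4.** *There is a vertex $k_0>0$, on the leaf through $e_2$, such that:*

1. *$\kappa$ is defined on $(0,k_0)$ and maps it increasingly onto $(0,\infty)$;*
2. *the intervals $(-\infty,0)$ and $(k_0,\infty)$ contain no vertex and no point of $Z$.*

*Proof.* Consider the real flow of $V$ in the positive octant. There $x$ and $z$ increase and $y$ decreases.

An orbit starting at $(x,1,z)$, with $x,z\ge0$ and $xz=0$, enters the open octant. While $y\ge0$ it grows at most polynomially, and after any positive time $y$ decreases at a rate bounded below. So it reaches $y=0$ transversely in finite time. In the same way, the backward orbit of $(1,0,z)$, $z>0$, reaches $xz=0$ in finite time.

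The exit map is thus a continuous bijection, hence a homeomorphism, from the open arc $\{[x:1:z]:x,z\ge0,\ xz=0\}$ onto $\{k>0\}$. Let $k_0$ be the image of $e_2$. The orbit of $(0,1,z)$ exits within time $z^{-d}$, so its value of $k$ tends to infinity with $z$. Hence the side $x=0$ maps onto $(k_0,\infty)$, and the side $z=0$ maps onto $(0,k_0)$.

An orbit from the side $z=0$ starts at $p=q=0$. By (2), the inequality $q<1/(d+1)$ persists, so $p$ increases from $0$ to $\infty$ with $\dot p>0$. The orbit is therefore a solution of (3), and $\kappa$ is the initial value of $(y/x)^{N/(d+1)}$. This proves (1).

On an orbit from the side $x=0$, the real function $\beta$ is negative at entry and positive at exit. So the orbit crosses $B$ at a point with $xyz\ne0$. By (G1), its leaf lies in $D$ and contains no $e_i$. This proves (2) for $(k_0,\infty)$. It also proves it for $(-\infty,0)$, since $\sigma[1:0:-u]=[0:u:1]$ and $N$ is odd. ∎

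Put
$$\psi=-1/\kappa,\qquad F=\psi^{d+1}.$$
Let $k$ be nonreal or in $(0,k_0)$. Using principal powers, the corresponding solution of (3) lifts to the leaf path $[1:Q^{(d+1)/N}:K^{1/N}]$. Its endpoints are regular points of the foliation. Writing $\sim$ for "lies on the same leaf as", we obtain
$$[1:0:k^{1/N}]\ \sim\ [1:\kappa^{(d+1)/N}:0]=\sigma^{-1}\bigl[1:0:(-1)^{d+1}\kappa^{-(d+1)/N}\bigr]. \tag{5}$$
The $k$-coordinate of the last bracket is $F(k)$. In particular,
$$k\in Z\iff F(k)\in Z. \tag{6}$$

## 4. The Julia set of $\mathcal J_d$

### A tiling by triangles

The surface $B$ has Euler characteristic $3-N$. By Riemann–Hurwitz, $B/G$ is a sphere, with three marked points $e_1,e_2,e_3$. Conjugation acts on it as reflection in the circle through these points. This circle consists of three *edges* and bounds two *hemispheres*. The map $\sigma$ preserves each hemisphere and permutes the edges cyclically.

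The projection $\Pi$ induces a holomorphic map
$$\varpi:\widehat{\mathbb C}\setminus Z\to B/G$$
that commutes with conjugation. It has local degree $1$ at $\infty$ and $d+1$ at $0$. By (5),
$$\varpi\circ F=\sigma\circ\varpi. \tag{7}$$

**Lemma 5.** *The map $\varpi$ is a branched covering, possibly of infinite degree, branched only over the marked points.*

*Proof.* Apply Lemma 1 with $L\subset X$. Let $O\subset L$ be a small disc about $e_1$, on a neighbourhood of whose closure $\Pi$ has the form $t\mapsto t^{d+1}$. It suffices to show that, for each $m\in(L\cap D)\setminus O$, the local inverse of $\Pi|_L$ sending $\Pi(m)$ to $m$ exists on a disc of radius independent of $m$. For then each component of the preimage of a small disc either lies in $O$ or maps biholomorphically onto that disc.

Let $n\ge0$ be least with $\Phi^{n+1}(m)\in A$. Then $\Phi^n(m)$ lies in the compact subset $X\cap\Phi^{-1}(\overline A)$ of $D$. So, for a fixed small $r'$, the map $\Pi$ has an inverse branch on a disc of fixed radius about $\Pi(m)$, with values in $T_{\Phi^n(m)}(r')$. The contraction $f_m\circ\dots\circ f_{\Phi^{n-1}(m)}$ carries these values into $T_m(r')$. Since $L$ is uniformly transverse to the foliation outside $O$, we can then slide them along plaques into $L$. ∎

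Call a component of the preimage of an open hemisphere a *tile*. By Lemma 5, the closure of a tile misses $Z$ and maps homeomorphically onto the closed hemisphere. No tile meets the real axis. There is exactly one tile $\Delta\subset\mathbb H$ whose closure contains $\infty$.

By Lemma 4, two sides of $\Delta$ are $[-\infty,0]$ and $[k_0,\infty]$. The third side $\Gamma$ joins $0$ to $k_0$. If an interior point of $\Gamma$ were real, uniqueness of path lifting would make all of $\Gamma$ real. Then $\Delta=\mathbb H$, contradicting the local degree $d+1$ at $0$.

So $\Gamma$ divides $\mathbb H$ into $\Delta$ and a Jordan domain $U$ with boundary $\Gamma\cup[0,k_0]$. Let $\widehat U$ be the union of $U$, its mirror image, and $(0,k_0)$. The complement of $\widehat U$ is the union of two closed tiles. Hence
$$Z\subset\widehat U\subsetneq\Omega:=\mathbb C\setminus(-\infty,0].$$

**Lemma 6.** *The map $\psi$ sends $\widehat U$ conformally onto the sector*
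$$\frac{\pi}{d+1}<\arg\psi<2\pi-\frac{\pi}{d+1}.$$

*Proof.* By Lemma 3 and (7), $F$ maps $\Delta$ conformally onto a tile and extends to a homeomorphism of the closures. For small $k<0$, the number $\psi(k)$ is large and positive, and $\psi'(k)>0$. So $F$ sends points just above $k$ to points just above $(k_0,\infty)$. Hence $F(\Delta)=\Delta$. By connectedness, $0<\arg\psi<\pi/(d+1)$ throughout $\Delta$.

By (7), $F$ permutes the corners of $\Delta$ as $0\mapsto\infty\mapsto k_0\mapsto0$. So it maps $\Gamma$ onto $[-\infty,0]$, and $\psi$ maps the interior of $\Gamma$ onto the ray of argument $\pi/(d+1)$. By Lemma 4, $\psi$ maps $(0,k_0)$ onto the negative real axis.

The map $\psi$ is meromorphic at $0$, and it tends to $0$ at $k_0$ along both boundary arcs of $U$. It takes $U$ into $\mathbb H$, so Lindelöf's theorem shows that it also tends to $0$ at $k_0$ from within $U$. Thus $\psi$ is continuous on $\overline U$ and maps $\partial U$ homeomorphically onto the boundary of the sector $\{\pi/(d+1)<\arg<\pi\}$. It follows that $\psi(U)$ is this sector. Schwarz reflection completes the proof. ∎

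### The Cantor set

By Lemma 6, the formulas
$$g_j(k)=\psi^{-1}\bigl(e^{2\pi ij/(d+1)}k^{1/(d+1)}\bigr),\qquad j=1,\dots,d,$$
define univalent maps $\Omega\to\widehat U$ with disjoint images. They are all the inverse branches of $F|_{\widehat U}$ over $\Omega$.

**Proposition 7.** *The set $Z$ is a Cantor set, and $F|_Z$ is conjugate to the full one-sided shift on $d$ symbols. Every leaf in $J$ meets $L$. Consequently $J$ is transversely a Cantor set.*

*Proof.* The closure of any leaf meets $L$. Otherwise the leaf would be a bounded orbit of a polynomial vector field on $\mathbb C^2$. Its flow would exist for all complex times, contradicting Liouville's theorem.

Since $L$ is transverse to the foliation along $J\cap L$, every leaf in $J$ itself meets $L$. The separatrices have nontrivial holonomy, so they lie in $J$. Hence $Z\ne\emptyset$.

By (6) and the inclusion $Z\subset\widehat U\subset\Omega$,
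$$Z=g_1(Z)\sqcup\dots\sqcup g_d(Z). \tag{8}$$
No $g_j$ maps $\Omega$ onto itself. By Schwarz–Pick, the $g_j$ therefore contract the hyperbolic metric of $\Omega$ uniformly on every closed hyperbolic disc. So the sets $g_{j_1}\circ\dots\circ g_{j_n}(Z)$ have exponentially small diameters. By (8), the coding map $\{1,\dots,d\}^{\mathbb N}\to Z$ is a homeomorphism, and it conjugates the shift to $F$.

Finally, $J\cap L$ consists of $N$ disjoint copies of $Z$. By holonomy, the intersection of $J$ with any transversal is locally homeomorphic to $J\cap L$. ∎

**Proposition 8.** *The closure of every leaf $\ell$ of $\mathcal J_d$ is $\ell\cup J$.*

*Proof.* For $k\in\Omega$ put $\iota(k)=[1:0:k^{1/N}]$. We have
$$\log\kappa(g_j(k))=i\pi-\frac{2\pi ij+\log k}{d+1}.$$
Substituting this in (5) gives
$$\iota(g_j(k))\sim\rho_j\,\iota(k),\qquad \rho_j=\sigma^{-1}\tau^{j+j_0},\qquad j_0=\tfrac12(d+1)(N-1). \tag{9}$$
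Since $\rho_1^{-1}\rho_2=\tau$, the $\rho_j$ generate $\widehat G$. This group is finite, so they also generate it as a semigroup.

Every leaf contains a point $\alpha\iota(k)$ with $\alpha\in\widehat G$ and $k\in\Omega$. For leaves in $J$, this follows from Proposition 7. For leaves in $D$, note that $\varpi(\Omega\setminus Z)$ contains both open hemispheres and the half-open edge $\varpi([k_0,\infty))$. Its $\sigma$-translates therefore cover $B/G$.

Let $\alpha\iota(k)\in\ell$. By (9), $\ell$ contains every point
$$\alpha(\rho_{j_1}\cdots\rho_{j_n})^{-1}\,\iota\bigl(g_{j_1}\circ\dots\circ g_{j_n}(k)\bigr).$$
Any point of $J\cap L$ has the form $\alpha'\iota(k')$ with $\alpha'\in G$ and $k'\in Z$. Take $j_1,\dots,j_l$ to be the first $l$ symbols of $k'$, and append symbols so that $\rho_{j_1}\cdots\rho_{j_n}=(\alpha')^{-1}\alpha$.

A closed hyperbolic neighbourhood of $Z$ large enough to contain $k$ is mapped into itself and uniformly contracted by every $g_j$. So the resulting points of $\ell$ converge to $\alpha'\iota(k')$ as $l\to\infty$.

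Thus $\overline\ell$ contains $J\cap L$, and hence every leaf in $J$. These include the separatrices, so $\overline\ell\supset J$. The reverse inclusion $\overline\ell\subset\ell\cup J$ holds because $J$ is closed and the fibres of $\Pi$ are closed in $D$. ∎

## 5. Proof of Theorem B

The topological assertions follow from Propositions 7 and 8 by conjugacy. It remains to bound the dimension. Let $\mathcal F_0\in\mathcal C_d$, and use the notation of Lemma 1.

**Lemma 9.** *After shrinking $P$, the following holds for all $a\in P$. For each compact subset of a transversal that is disjoint from $D_a$, the $\epsilon$-neighbourhood has area $O(\epsilon^\theta)$ for some $\theta>0$. In particular $D_a$ is dense. Its complement has transverse Hausdorff dimension less than $2$.*

*Proof.* By Proposition 7, $D_0$ meets every disc $T_m(r)$, $m\in X$. By compactness and openness, for small $P$ every such disc contains a disc of a fixed radius lying in $D_a$.

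Let $m\in X\setminus D_a$. For each $n$, the map $f_m\circ\dots\circ f_{\Phi^{n-1}(m)}$ is univalent on $T_{\Phi^n(m)}(2r)$. Let $\delta_n$ be the modulus of its derivative at $0$. Then $c\le\delta_{n+1}/\delta_n\le1/2$. By Koebe's distortion theorem, $T_m(C\delta_n)$ contains a disc of radius $c\delta_n$ lying in $D_a$.

So the complement of $D_a$ is transversely porous at all small scales, with constants uniform on $X$. By the usual subdivision of squares, a porous compact planar set satisfies the stated area bound, with $\theta$ depending only on the porosity constant. Its dimension is at most $2-\theta$. Holonomy along the paths $\gamma_m$ transfers these conclusions to all transversals. ∎

Taking $a=0$ completes the proof of Theorem B.

## 6. Proof of Theorem A

We construct an infinitesimal conjugacy and integrate it. Normal vector fields of the same regularity appear in the work of Ghys, Gómez-Mont and Saludes [GGS].

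Fix $a\in P$ and a tangent vector $\xi$ to $P$ at $a$. Let $\nu_a=TM_a/T\mathcal F_a$ be the normal bundle. In a flow box, let $\zeta(m,a)$ be a transverse coordinate that is constant on plaques and holomorphic in $(m,a)$. For a section $v$ of $\nu_a$, put
$$u=d\zeta(v)+\partial_\xi\zeta .$$
Under a change of coordinate $\tilde\zeta=\phi(\zeta,a)$,
$$\tilde u=\phi_\zeta\,u+\partial_\xi\phi. \tag{10}$$
Call $v$ *$\xi$-invariant* if $u$ is constant on plaques, so that $u=u(\zeta)$. By (10), this condition does not depend on the chart. It determines $v$ along any leaf path from its initial value.

**Proposition 10.** *Every smooth section of $\nu_a$ over $B$ extends uniquely to a continuous $\xi$-invariant section $v$ on $M_a$. In flow boxes, for nearby $\zeta_1,\zeta_2$,*
$$|u(\zeta_1)-u(\zeta_2)|\le C|\zeta_1-\zeta_2|\log\frac1{|\zeta_1-\zeta_2|}. \tag{11}$$
*The distribution $\bar\partial u$ is a bounded function, equal to the ordinary derivative on $D_a$. If $v|_B=0$, the bounds are locally uniform in $(a,\xi)$, and $v$ is jointly continuous in $(m,a,\xi)$.*

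*Proof.* By Lemma 2, there is a unique invariant extension to $D_a$, and it is smooth. If $v|_B=0$, it is also smooth in the parameters. Identify the restriction of $v$ to the normal disc at $m$ with a vector field $v_m(t)\partial_t$.

If $m\in X$ and $\Phi(m)\notin A$, formula (10) gives, at points of $D_a$,
$$v_m(f_m(t))=f_m'(t)\,v_{\Phi(m)}(t)+c_m(t). \tag{12}$$
Here $c_m$ is the derivative in the direction $\xi$ of the holonomy between the two fixed discs. It is holomorphic and, by compactness, uniformly bounded on $|t|<2r$.

*Boundedness.* The section $v$ is bounded on the compact set $X_0=X\cap\Phi^{-1}(\overline A)\subset D_a$. Elsewhere on $X\cap D_a$, (12) gives
$$|v_m(0)|\le\tfrac12|v_{\Phi(m)}(0)|+C.$$
Every $\Phi$-orbit in $X\cap D_a$ reaches $X_0$, so $v$ is bounded on $X\cap D_a$. One further application of $\Phi$ bounds $v$ on the intersection of $D_a$ with any compact subset of $M_a$.

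*Modulus of continuity.* For $m\in X\cap D_a$ and $t\in T_m(r)\cap D_a$ with $t\ne0$, put
$$\Theta_m(t)=\frac{v_m(t)-v_m(0)}{t}.$$
Uniformly in $m$, we have $f_m(t)=f_m'(0)t(1+O(t))$ and $f_m'(t)=f_m'(0)(1+O(t))$, with $|f_m'(0)|\ge c$. Together with (12) and the boundedness of $v$, this gives
$$|\Theta_m(f_m(t))-\Theta_{\Phi(m)}(t)|\le C. \tag{13}$$

Each image $f_m(T_{\Phi(m)}(r))$ contains $T_m(r_1)$ for a fixed $r_1>0$. Replace $(m,t)$ by $(\Phi(m),f_m^{-1}(t))$ repeatedly, until $m\in X_0$ or $|t|\ge r_1$. Each step at least doubles $|t|$, so there are $O(\log(1/|t|))$ steps.

At the last step $\Theta$ is uniformly bounded, by smoothness of $v$ near $X_0$ and boundedness of $v$. Hence (13) gives $|\Theta_m(t)|\le C\log(1/|t|)$.

By (10), and one application of $\Phi$ for points outside $X$, this proves (11) on $D_a$. Since $D_a$ is dense, $u$ extends uniquely, and the extension defines an invariant section.

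When $v|_B=0$, all the constants are locally uniform in the parameters. Joint continuity follows from this equicontinuity and from continuity on the open set $\{(m,a):m\in D_a\}$, whose slices are dense.

*The derivative $\bar\partial u$.* By (10), $|\bar\partial u|$ is holonomy invariant on $D_a$. It is therefore bounded by its maximum on $B$.

Mollify $u$ at scale $\epsilon$. At distance more than $\epsilon$ from the complement of $D_a$, the function $\bar\partial u_\epsilon$ is the mollification of the ordinary derivative. On the remaining set, (11) bounds it by $C\log(1/\epsilon)$, and this set has area $O(\epsilon^\theta)$ by Lemma 9. So $\bar\partial u_\epsilon$ converges in $L^1_{\rm loc}$ to the ordinary derivative. ∎

### Near the singular points

Use the coordinates (1). Let $Y$ be a vector representing $v$, and put
$$\dot w=dw(Y)+\partial_\xi w,\qquad \varphi=w_1\dot w_2-\lambda w_2\dot w_1.$$
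The function $\varphi$ does not depend on the representative. For the first integral $\zeta=\log w_2-\lambda\log w_1$, we find
$$u=\frac{\varphi}{w_1w_2}-(\partial_\xi\lambda)\log w_1.$$
Invariance therefore gives
$$\varphi(e^tw_1,e^{\lambda t}w_2)=e^{(1+\lambda)t}\bigl(\varphi(w)+t\,(\partial_\xi\lambda)\,w_1w_2\bigr),$$
and by continuity this also holds on the axes. Following radial paths inward from $|w|=\varepsilon$ yields
$$|\varphi(w)|\le C|w|^2\log(1/|w|). \tag{14}$$
The representative $Y$ for which $|\dot w|$ is least thus satisfies
$$|\dot w|\le C|w|\log(1/|w|). \tag{15}$$

### Integration

Given $a\in P$, consider the path $\mathcal F_{sa}$, $0\le s\le1$, with velocity $\xi=a$. Let $v_s$ be the invariant section that vanishes on $B$. Represent it by a vector field $Y_s$ on $M_{sa}$. Near the singular points use the representative in (15), elsewhere use the one orthogonal to the leaves, and join them by a partition of unity.

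The field $Y_s$ is jointly continuous and vanishes on $B$. By (11), it is locally log-Lipschitz in space, uniformly in $s$. By Osgood's theorem, it has unique trajectories, which depend continuously on their initial points.

By (15), $\log\log(1/|w|)$ changes at a bounded rate along trajectories near a singular point. So trajectories never reach the singular points, in either time direction, and those that start close to one stay close to it. The flow therefore extends to an isotopy $h_s$ of $\mathbb P^2$ that carries singular points to singular points.

In a flow box, the transverse coordinate of a trajectory satisfies $\partial_s\zeta=u_s(\zeta)$. This equation also has unique solutions, so $h_s$ and its inverse send plaques to plaques. Hence $h_1$ conjugates $\mathcal F_0$ to $\mathcal F_a$, and $P\subset\mathcal C_d$.

Reimann's theorem [R] says that a continuous, compactly supported, time-dependent vector field on $\mathbb C$ with uniformly bounded distributional $\bar\partial$-derivative has a quasiconformal flow. Applying it to cut-offs of $u_s$ shows that $h_1$ is transversely quasiconformal.

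Since $h_1$ fixes $B$ pointwise, its dilatation on $D_0$ is that of the identity of $B$ between the two transverse complex structures. This tends to $1$ as $a\to0$. The complement of $D_0$ has zero transverse measure, so the same bound holds globally. This proves Theorem A. It also shows that $D(\mathcal F_a)=D_a$. ∎

## 7. Proof of Theorem C

**(1)** As in [AD] for $d=2$, we use the symmetries. Transverse coordinates for $\mathcal J_d$ at $e_1,e_2,e_3$ are $y/x$, $z/y$ and $x/z$. So $\tau$ acts on $B$ with three fixed points, whose multipliers are $\omega^{d+1},\omega^{-d},\omega^{-1}$.

Let $\mathcal K$ be the curve $x^{d+1}y+y^{d+1}z+z^{d+1}x=0$. At a singular point of $\mathcal K$, the three monomials would satisfy a homogeneous linear system of determinant $(d+1)^3+1$, so all would vanish. This happens only at the points $e_i$, which are smooth. So $\mathcal K$ is smooth, of genus $d(d+1)/2$.

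The curve $\mathcal K$ is $\tau$-invariant, and $\mathcal K/G$ is a sphere by Riemann–Hurwitz. In the local coordinates $z/x$, $x/y$ and $y/z$ at $e_1,e_2,e_3$, the multipliers of $\tau^{-1}$ are $\omega^{-1},\omega^{d+1},\omega^{-d}$.

Thus $B$ and $\mathcal K$ are cyclic covers of the sphere of degree $N$, branched over three points, with the same local monodromies up to order. Every permutation of three points is realized by a Möbius map. So the two curves are isomorphic.

**(2)** The manifold $B\times P$ is transverse to the foliation formed by all the $\mathcal F_a$. The charts $(\zeta,a)$ make it a holomorphic family of compact curves over $P$, with fibres $B(\mathcal F_a)$. The Kodaira–Spencer class of $\xi$ vanishes exactly when $\xi$ has a holomorphic lift $u\,\partial_\zeta+\xi$ along the fibre.

Suppose such a lift exists. It defines a smooth section of $\nu_a$ over $B$. Its extension $v$ from Proposition 10 satisfies $\bar\partial u=0$ in the sense of distributions. So $v$ is holomorphic on $M_a$.

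Near a singular point, $\varphi$ extends holomorphically, and it vanishes at that point by (14). It therefore lies in the ideal $(w_1,w_2)$, so $v$ is represented there by a holomorphic vector field. Local holomorphic representatives of $v$ differ by sections of $T\mathcal F_a=\mathcal O(1-d)$. Since $H^1(\mathbb P^2,\mathcal O(1-d))=0$, the section $v$ is represented by a global holomorphic vector field $Y$.

Let $\xi_Y$ be the velocity with which the flow of $Y$ moves $\mathcal F_a$. Then $Y$ is $\xi_Y$-invariant. So the zero section is $\eta$-invariant for $\eta=\xi-\xi_Y$, which means that $\partial_\eta\zeta$ is constant on plaques.

Let $E_a\in H^0(\mathbb P^2,T\mathbb P^2(d-1))$ define $\mathcal F_a$. Differentiating $E_a(\zeta)=0$ in the direction $\eta$ shows that $\partial_\eta E_a$ is tangent to $\mathcal F_a$. Since $E_a$ has isolated zeros, $\partial_\eta E_a$ is a constant multiple of $E_a$. Hence $\eta=0$, and $\xi$ is tangent to the $\mathrm{PGL}_3(\mathbb C)$-orbit.

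Conversely, each holomorphic vector field $Y$ on $\mathbb P^2$ provides a holomorphic lift of $\xi_Y$. This identifies the kernel.

If $\xi_Y=0$, this lift is a holomorphic vector field on a curve of genus at least three, so it vanishes. Then $Y$ is a section of $\mathcal O(1-d)$, so $Y=0$. The kernel therefore has dimension $8$.

Since $\dim\operatorname{Fol}(\mathbb P^2,d)=d^2+4d+2$, the rank is $d^2+4d-6$. The Teichmüller space has dimension $3d(d+1)/2-3$, which exceeds this rank by $(d-2)(d-3)/2$. For $d=2,3$, the inverse function theorem gives the last assertion. ∎

## References

[AD] A. Alvarez and B. Deroin, *Stabilité structurelle du feuilletage de Jouanolou de degré 2*, Publ. Math. IHÉS 141 (2025), 191–247.

[CF] C. Camacho and L. H. de Figueiredo, *The dynamics of the Jouanolou foliation on the complex projective 2-space*, Ergodic Theory Dynam. Systems 21 (2001).

[CR] M. Corrêa and F. Reis, *Singularities in leaf closures on complex surfaces*, arXiv:2611.12402.

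[D] B. Deroin, survey article for the Proceedings of the ICM 2026, Section 4 (numbering as quoted in [G]).

[G] S. Gehlawat, *Structural stability of the Jouanolou foliations in every degree*, arXiv:2609.35597.

[GGS] É. Ghys, X. Gómez-Mont and J. Saludes, *Fatou and Julia components of transversely holomorphic foliations*, Monogr. Enseign. Math. 38 (2001).

[H] T. Harui, *Automorphism groups of smooth plane curves*, arXiv:1306.5842.

[MMNS] A. Maciejewski, J. Moulin Ollagnier, A. Nowicki and J.-M. Strelcyn, *Around Jouanolou non-integrability theorem*, Indag. Math. 11 (2000).

[R] H. M. Reimann, *Ordinary differential equations and quasiconformal mappings*, Invent. Math. 33 (1976), 247–270.
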